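\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\Z{\mathbb Z}
\newcommand\eps{\varepsilon}
\newcommand\A{\mathcal A}
\newcommand\Dc{\mathcal D}
\newcommand\Ec{\mathcal E}
\newcommand\I{\mathcal I}
\newcommand\K{\mathcal K}
\newcommand\Lc{\mathcal L}
\newcommand\M{\mathcal M}
\newcommand\Nc{\mathcal N}
\newcommand\Tc{\mathcal T}
\newcommand\Uc{\mathcal U}
\newcommand\V{\mathcal V}
\newcommand\W{\mathcal W}
\newcommand\Ord{\mathcal O}
\newcommand\bxi{\boldsymbol\xi}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\sech{\operatorname{sech}}
\newcommand\scprod[2]{\langle#1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

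\title{Diffusion in Arnold's model with polynomially related parameters
and an arbitrary analytic perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Arnold's Hamiltonian
$\frac12(I^2+y^2)+\eps(\cos x-1)(1+\mu f(t,\varphi))$ in the singular regime
$0<|\mu|\le\eps^r$, $r>2$, where the whiskered tori have two fast frequencies
and their splitting is exponentially small. We prove that, for every
real-analytic $f$ with two independent harmonics, the action $I$ drifts by any
prescribed amount, for all small $\eps$ and all such $\mu$. For the remaining
functions $f$ there is a first integral. No genericity or arithmetic condition
is imposed, and no value of the parameters is excluded. If $f$ is a
trigonometric polynomial, as in Arnold's example of 1964, the drift covers any
prescribed interval. The proof does not identify the dominant harmonics of the
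splitting. It shows that, if a torus cannot be crossed by means of homoclinic
orbits with at most three bumps, then its splitting has a symmetry to infinite
order. This symmetry is continued to the complex singularity of the separatrix,
where it contradicts the Melnikov approximation.
\par\medskip\noindent
\emph{Keywords}: Arnold diffusion, splitting of separatrices, whiskered tori,
multi-bump homoclinic orbits.
\end{abstract}

\section{Introduction and setup}

\subsection{Background and state of the art}

The first nearly-integrable Hamiltonian whose actions were shown to drift by an
amount of order one is due to Arnold \cite{Arn64}. It has two parameters:
$\eps$ creates a line of whiskered tori, and $\mu$ splits their whiskers. Arnold
detected the splitting by a first order computation in $\mu$. Its outcome is
exponentially small in $\eps$, so he had to take $\mu$ exponentially small as
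well. It is an old question whether the drift survives when $\mu$ is a
\emph{power} of $\eps$ (see \cite{Loc99}). The question is stated as open, even
for Arnold's own perturbation, in \cite[\S2.3.2]{BSM23}.

This question has motivated much of the theory of \emph{exponentially small
splitting} with two fast frequencies
\cite{Sim94,DGJS97,Sau01,LMS03,DG04}. The work closest to ours is that of
Delshams, Gonchenko and Guti\'errez \cite{DGG16}. For a torus with a quadratic
frequency ratio and a perturbation containing all harmonics, they locate the two
dominant harmonics of the splitting potential and deduce the existence of
transverse homoclinic orbits. Three obstacles separate results of this kind from
diffusion.
\begin{itemize}
\item They depend on the arithmetic of the frequency ratio, whereas a drifting
orbit has to go through a whole interval of ratios by exponentially small steps.
\item They leave out, in general, the \emph{transition values} of $\eps$, at
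which the dominant harmonics change.
\item They need lower bounds for Fourier coefficients of high order. For a
trigonometric polynomial the dominant harmonics appear only at an unbounded
order in $\mu$; see the formal study \cite{SV01}.
\end{itemize}
A polynomial relation between the parameters can be handled when the tori also
have slow frequencies, as in the isochronous systems of \cite{BB01}.

Another line of research removes the degeneracies of the splitting by changing
the Hamiltonian. Diffusion is known for \emph{generic} smooth perturbations of
convex integrable systems \cite{BKZ16,KZ20,CX15}, and for generic analytic
systems with hyperbolicity of order one \cite{GT17,CL22,DZ24}. The recent
preprint \cite{Gul26} treats a residual set of analytic perturbations of a
generic integrable Hamiltonian. Such theorems do not decide whether a given
system diffuses.

In this paper we settle the question for Arnold's model and for every analytic
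perturbation. We make no attempt to find the dominant harmonics, or to prove that
the primary homoclinic orbits are transverse. We ask instead what a torus that
\emph{cannot} be crossed would look like. Its minimal homoclinic orbits with
one, two and three bumps must fill curves. We show that these curves are
parallel, and deduce that the hyperbolic action with which the unstable whisker
comes back to the torus is, to infinite order, a function of one variable. Unlike
a degeneracy at a point, an identity of this kind can be continued to complex
time. Near the singularity of the separatrix the low harmonics of the
perturbation are no longer exponentially small, and two of them suffice to
contradict it.

Several ingredients are known. The description of the whiskers by the
Hamilton--Jacobi equation follows \cite{Sau01}, and the use of a complex strip
that almost reaches the singularity goes back to Lazutkin \cite{Laz03}. The
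variational construction of connecting orbits is due to Mather \cite{Mat93} and
Bessi \cite{Bes96}. Continua of minimal homoclinic orbits are the usual
obstruction in that method \cite{CY04,Ber10}. Accumulating homoclinic orbits are
used to force an analytic identity in Moser's proof of non-integrability
\cite{Mos73}, and one of our steps is modelled on the cocycle arguments of
Liv\v sic \cite{Liv71}.

\subsection{Setup}

We consider the time-periodic Hamiltonian
\begin{equation}\label{eq:H}
  H=\tfrac12(I^2+y^2)+\eps(\cos x-1)\bigl(1+\mu f(t,\varphi)\bigr),
  \qquad
  f(t,\varphi)=\sum_{k\in\Z^2}f_k\,e^{i(k_1t+k_2\varphi)},
\end{equation}
in the canonical variables $(x,y),(\varphi,I)\in\T\times\R$, with
$\T=\R/2\pi\Z$. The function $f$ is real, and $\sum|f_k|e^{\rho|k|}<\infty$ for
some $\rho>0$. Arnold's choice was $f=\sin\varphi+\cos t$. For each
$\Omega\in\R$ there is a \emph{whiskered torus}
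\[
  \Tc_\Omega=\{x=y=0,\ I=\Omega\}
\]
in the extended phase space, with frequency vector $\omega=(1,\Omega)$.

We say that $f$ has \emph{two independent harmonics} if $f_kf_{k'}\ne0$ for two
linearly independent vectors $k,k'$. Otherwise $f$ is a function of a single
angle $k_1t+k_2\varphi$, and $k_2H+k_1I$ is a first integral.

We call a ratio $\Omega$ \emph{exceptional} for $f$ if, for some real-analytic
function $c:\R\to\R$,
\begin{equation}\label{eq:exc}
  \partial_\varphi f=c(\varphi-\Omega t)\,(\partial_tf+\Omega\,\partial_\varphi f).
\end{equation}
For instance, $\Omega=0$ is exceptional for $f=\cos(t+\sin\varphi)$. If we write
\begin{equation}\label{eq:Bb}
  f(t,\chi+\Omega t)=\sum_bB_b(\chi)\,e^{ibt},
  \qquad
  B_b(\chi)=\sum_{\scprod k\omega=b}f_k\,e^{ik_2\chi},
\end{equation}
then (\ref{eq:exc}) says that $B_b'=ibcB_b$ for all $b$.

To study a given torus $\Tc_\Omega$ we put $\lambda=\sqrt\eps$ and take
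$\lambda t$ as the new time, again denoted $t$. We write $\lambda y$ for the old
$y$, and set $I=\Omega+\lambda J$, $\varphi=\chi+\Omega t/\lambda$. With
$q=(x,\chi)$ and $\dot q=(y,J)$, the system becomes $\ddot q=\nabla U$, where
\begin{equation}\label{eq:U}
  U=(1-\cos x)(1+\mu F),
  \qquad
  F(\chi,t)=\sum_kf_k\,e^{i(k_2\chi+\beta_kt)},
  \qquad
  \beta_k=\frac{\scprod k\omega}\lambda .
\end{equation}
Its Hamiltonian is $\frac12|\dot q|^2-U$ and its Lagrangian is
$L=\frac12|\dot q|^2+U$. For $\mu=0$ the separatrix is $x_0(t)=4\arctan e^t$. We
let $x$ and $\xi=(\chi,t)$ vary in $\R$ and $\R^2$. The system is invariant
under the translations of $\xi$ by the lattice $\Gamma$ of the vectors
\[
  m=(\alpha_m,T_m)=2\pi\,(m_2-\Omega m_1,\ \lambda m_1),
  \qquad m_1,m_2\in\Z .
\]

\subsection{Main result}

\begin{theorem}[\emph{main result}]\label{thm:main}
Let $f$ be real-analytic with two independent harmonics, let $\K$ be a compact
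interval without exceptional ratios, and let $r>2$. There is $\eps_0>0$ such
that, for $0<\eps\le\eps_0$ and $0<|\mu|\le\eps^r$, the Hamiltonian~(\ref{eq:H})
has the following properties.
\begin{itemize}
\item[\rm(a)] Every irrational $\Omega\in\K$ has a neighborhood such that, for
any $\Omega',\Omega''$ in it, there is a heteroclinic orbit from
$\Tc_{\Omega'}$ to $\Tc_{\Omega''}$ along which the pendulum makes at most three
turns.
\item[\rm(b)] Given $\Omega_0,\dots,\Omega_n\in\K$ and neighborhoods of the tori
$\Tc_{\Omega_0},\dots,\Tc_{\Omega_n}$, there is an orbit that visits these
neighborhoods in this order.
\end{itemize}
\end{theorem}

The condition on $\K$ excludes at most one point.

\begin{proposition}\label{prop:exc}
If $f$ has two independent harmonics, it has at most one exceptional ratio, and
this ratio is rational. It has none if it is a trigonometric polynomial, or if
$f_k\ne0$ for all $k\ne0$.
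\end{proposition}

\begin{proof}
Let $\Omega$ be exceptional, and take $b\ne0$ with $B_b\not\equiv0$. Since $c$ is
real, $|B_b|$ is constant. If $\Omega$ is irrational or $f$ is a trigonometric
polynomial, then $B_b$ is a monomial and $c$ is constant. If there are two
exceptional ratios $\Omega\ne\Omega'$, the direction of $\nabla f$ depends only
on $\varphi-\Omega t$ and also only on $\varphi-\Omega't$, so it is constant. In
all these cases $f$ is annihilated by a constant vector field, and its harmonics
are collinear. Finally, $B_0'=0$ means that $f_k=0$ whenever $k\ne0$ and
$\scprod k\omega=0$.
\end{proof}

\begin{corollary}\label{cor:dich}
Let $f$ be real-analytic and $r>2$.
\begin{itemize}
\item[\rm(a)] If $f$ is a function of a single angle, the system has a first
integral, and the conclusion of Theorem~\ref{thm:main}(b) fails on every
interval of positive length.
\item[\rm(b)] Otherwise, for any $D>0$, all small $\eps$ and all
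$0<|\mu|\le\eps^r$, the action $I$ increases by more than $D$ along some orbit.
If moreover $f$ is a trigonometric polynomial, the orbit can be taken to go from
$I<I_-$ to $I>I_+$, for any $I_-<I_+$ fixed in advance.
\end{itemize}
\end{corollary}

\noindent{\bf Remarks.}
\begin{enumerate}
\item In the form~(\ref{eq:U}), our system is the one of \cite{DGG16} with twist
matrix $\operatorname{diag}(0,1)$ and with the factor $\cos x-1$ in the
perturbation. For this factor their estimates hold under the same condition
$r>2$. Their function $f$ contains all harmonics, so Theorem~\ref{thm:main}
applies to it on every interval, for all phases, and also at the transition
values of $\eps$.
\item We do not claim that the connections are transverse, and we give no
estimate of $\eps_0$ or of the diffusion time.
\item As in Arnold's example, we use that the perturbation vanishes on the tori.
Perturbations that open gaps among them are not covered, and neither is the case
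of $\mu$ independent of $\eps$. We also leave open whether an exceptional ratio
is crossed.
\end{enumerate}

\noindent\textbf{\emph{Organization of the paper.}}\quad
Section~\ref{sect:var} gives three variational conditions, any of which allows
orbits to cross a torus. In Section~\ref{sect:rigid} we assume that all of them
fail, and obtain the symmetry of the splitting (Proposition~\ref{prop:rigid}).
These two sections only require $|\mu|\le\mu_0(f)$. In
Section~\ref{sect:complex} we continue the symmetry to complex time and prove
Theorem~\ref{thm:main}.

The letters $C,c$ denote positive constants. We call an estimate \emph{uniform}
if its constants depend only on $f$. The estimates of Lemmas~\ref{lm:whisk}
and~\ref{lm:nf}(b) and of Section~\ref{sect:complex} are uniform. Elsewhere
$\eps,\mu,\Omega$ are fixed, and the constants may depend on them unless we say
otherwise.

\section{Multi-bump orbits and the crossing of a torus}\label{sect:var}

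\subsection{Whiskers and the splitting potential}

The signs $+$ and $-$ refer to the unstable and the stable whisker. For small
$\mu$ the Riccati equation $\partial_tp+p^2=1+\mu F$ has two $\Gamma$-periodic
solutions $p^\pm(\chi,t)=\pm1+\Ord(\mu)$. They are obtained by contraction,
because $\partial_t\pm2$ has an inverse of norm $1/2$ on bounded functions. We
define
\begin{equation}\label{eq:uv}
  a=\frac{p^+-p^-}2,\qquad
  \Lambda(\chi,t)=\int_0^ta(\chi,t')\,dt',\qquad
  u=\frac{y-p^-x}{\sqrt{2a}},\qquad v=\frac{y-p^+x}{\sqrt{2a}} .
\end{equation}
For fixed $\xi$ we have $du\wedge dv=dx\wedge dy$, and the equations linearized
at the torus are $\dot u=au$, $\dot v=-av$.

\begin{lemma}\label{lm:whisk}
The following holds uniformly for $|\mu|\le\mu_0$.
\begin{itemize}
\item[\rm(a)] Over $\pm x\in[0,4]$ the whiskers of $\Tc_\Omega$ are the graphs
$\dot q=\nabla S^\pm$ of analytic $\Gamma$-periodic solutions
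$S^\pm(x,\xi)=\pm4(1-\cos\frac x2)+\Ord(\mu x^2)$ of
$\partial_tS+\frac12|\nabla S|^2=U$. They depend continuously on $\Omega$,
together with their gradients.
\item[\rm(b)] Along the orbits on these graphs, $|x|$ decays at least like
$e^{-3|t|/4}$ as $t\to\mp\infty$, and the limits
\[
  \chi^\pm=\lim_{t\to\mp\infty}\chi,\qquad
  \sigma^+=\lim_{t\to-\infty}\bigl(\ln u-\Lambda(\chi^+,t)\bigr),\qquad
  \sigma^-=\lim_{t\to+\infty}\bigl(\ln v+\Lambda(\chi^-,t)\bigr)
\]
exist. As functions of a point $(x,\xi)$ of the orbit they satisfy
\[
  \chi^\pm=\chi+\Ord(\mu x^2),\qquad
  w^\pm:=\pm e^{\sigma^\pm\pm\Lambda(\chi^\pm,t)}
  =4\sqrt2\,\tan\tfrac x4+\Ord(\mu x),
\]
and $\partial_xw^\pm=\sqrt{2a}$ at $x=0$.
\item[\rm(c)] The functions $S^\pm,\chi^\pm,w^\pm$ are analytic, and extend
holomorphically, with the same bounds, to a fixed complex neighborhood in
$(x,\chi,\mu)$ that contains the strip $|\im\chi|\le\rho/2$.
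\end{itemize}
\end{lemma}

\begin{proof}
This is the usual construction of strong invariant manifolds. We recall it for
the sign $+$, to show its uniformity. Prescribe $\chi^+$ and a small value
$x(t_0)$, and solve
\[
  \ddot x-x=(1+\mu F)\sin x-x,\qquad
  \ddot\chi=\mu(1-\cos x)\,\partial_\chi F
\]
on $(-\infty,t_0]$, measuring $x$ and $\chi-\chi^+$ against the weights
$e^{3(t-t_0)/4}$ and $e^{3(t-t_0)/2}$. The operators on the left have bounded
inverses and the right hand sides have small Lipschitz constants. Only the
supremum of $|F|$ on $|\im\chi|<\rho$ enters, and no time derivative. The fixed
point is analytic in the data and in $\mu$, and continuous in $\Omega$. Flowing
for a bounded time extends the graph to $x\le4$. Let $S^+$ be the integral of $L$
from $-\infty$; the first variation formula gives (a). Along these orbits
$\dot u=(a(\chi^+,t)+\Ord(u^2))u$, so $\sigma^+$ exists and
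$w^+=u\,(1+\Ord(u^2))$. The $\Ord(\mu)$ terms come from Cauchy estimates
in~$\mu$.
\end{proof}

When the argument $x$ is omitted, $S^\pm,\chi^\pm,\sigma^\pm,w^\pm$ are evaluated
on the section $x=\pm\pi$. Each orbit on the graphs crosses its section once,
transversely. Hence $(\chi^+,\sigma^+)$ and $(\chi^-,\sigma^-)$ are two global
analytic systems of coordinates on the plane of $\xi$. Putting
$\Lambda_m=\Lambda(\cdot,T_m)$, we have
\begin{equation}\label{eq:transl}
  \chi^+(\xi+m)=\chi^+(\xi)+\alpha_m,\qquad
  \sigma^+(\xi+m)=\sigma^+(\xi)-\Lambda_m\bigl(\chi^+(\xi)+\alpha_m\bigr).
\end{equation}
The \emph{splitting potential} is $\Lc(\xi)=S^+(\xi)-S^-(\xi)$. Linearizing the
Hamilton--Jacobi equation at $\mu=0$ and using (c), we get, uniformly,
\begin{equation}\label{eq:meln}
  \Lc(\chi,t)=8+\mu\sum_k\frac{2\pi\beta_k}{\sinh(\pi\beta_k/2)}\,
  f_k\,e^{i(k_2\chi+\beta_kt)}+\Ord(\mu^2).
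\end{equation}

\subsection{The action of a passage near the torus}

For $\xi=(\chi,t)$ and $\xi'=(\chi',t')$ with $T=t'-t>0$, let $A(\xi,\xi')$ be
the minimum of $\int L$ over the paths from $(-\pi,\xi)$ to $(\pi,\xi')$.
Minimizers exist and are solutions. A minimizer cannot take the same value
$x\in\pi\Z$ twice: reflecting the piece in between about that value would give a
different minimizer that agrees with it on an interval. So it stays in
$|x|\le\pi$ and crosses $x=0$ once.

Let $S,X,w$ be equal to $S^\pm,\chi^\pm,w^\pm$ for $\pm x\ge0$. Then $S$ solves
the Hamilton--Jacobi equation on $|x|\le\pi$ and has a Lipschitz gradient. Along
any path, $L-\frac d{dt}S=\frac12|\Delta|^2$ with $\Delta=\dot q-\nabla S$.
Therefore
\begin{equation}\label{eq:R}
  R(\xi,\xi'):=A(\xi,\xi')-S^+(\xi')+S^-(\xi)=\min\frac12\int_t^{t'}|\Delta|^2 .
\end{equation}
By Lemma~\ref{lm:whisk}(b), along any path we also have
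\begin{equation}\label{eq:Xw}
  \dot X=\nabla X\cdot\Delta,\qquad
  \dot w=a(X,\cdot)\,|w|+\nabla w\cdot\Delta .
\end{equation}

\begin{lemma}\label{lm:pass}
Let $T$ be large and let $M=\chi^+(\xi')-\chi^-(\xi)$.
\begin{itemize}
\item[\rm(a)] $cM^2/T\le R\le CM^2/T+Ce^{-T/2}$.
\item[\rm(b)] Along a minimizer $|\Delta|\le C\sqrt R$. If $R$ is small, then
$|x|\le Ce^{-d/2}$, where $d$ is the time to the nearest end. Moreover the
minimizer is unique, and $A$ is differentiable at $(\xi,\xi')$.
\item[\rm(c)] Let $T\to\infty$ with $\xi$ bounded. If $R\le e^{-T/3}$, then
$\ln R\ge\sigma^-(\xi)+\sigma^+(\xi')-o(1)$. If $M=0$, then
$\ln R\le\sigma^-(\xi)+\sigma^+(\xi')+o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By (\ref{eq:Xw}) and the Cauchy--Schwarz inequality, $X$ varies by at most
$C\sqrt{TR}$ along a minimizer. For the upper bound, follow the stable orbit of
$\xi$ and then the unstable orbit of $\xi'$. Add to $\chi$ on each piece a linear
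function of slope $M/T$ that vanishes at the outer end, and join the two pieces
by a segment at the middle time.

(b) Differentiating the Hamilton--Jacobi equation gives
$\dot\Delta=-D^2S\,\Delta$, and the first bound follows. The constants in this
part are uniform. If $R$ and $\mu_0$ are small, then during a long fixed time
near each end the minimizer is close to the unperturbed separatrix. The function
$|x|$ is convex, so it is small in between. There it satisfies $|x|''\ge|x|/4$,
which gives the decay. On the segment joining two minimizers we thus have
\[
  U_{xx}\ge\tfrac34-2\sech^2d,\qquad
  |U_{x\chi}|+|U_{\chi\chi}|\le C|\mu|e^{-d/2}.
\]
Let $(x_1,\chi_1)$ be a variation vanishing at the ends. Writing
$x_1=g\tanh d$ on each half of the interval shows that
$\int\dot x_1^2\ge\int2x_1^2\sech^2d$. Also $\chi_1^2\le d\int\dot\chi_1^2$. So
the second variation is positive definite on the segment, and the two minimizers
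coincide. Since $A$ is locally semiconcave, uniqueness implies
differentiability.

(c) Let $t_0$ be the time at which the minimizer has $x=0$, and let
$\tilde\Lambda(s)=\int_t^sa(X,\cdot)$. Integrating (\ref{eq:Xw}) on both sides of
$t_0$,
\[
  |w^-(\xi)|=\int_t^{t_0}e^{\tilde\Lambda}\,\nabla w\cdot\Delta,\qquad
  w^+(\xi')\,e^{-\tilde\Lambda(t')}=\int_{t_0}^{t'}e^{-\tilde\Lambda}\,\nabla w\cdot\Delta .
\]
We have $|\nabla w|^2=2a+\Ord(x)$, and $x\to0$ on bounded intervals around $t_0$,
because $|\dot x|\le C|x|+|\Delta|$. So the integrals of
$e^{\pm2\tilde\Lambda}|\nabla w|^2$ over the two intervals are at most
$(1+o(1))e^{\pm2\tilde\Lambda(t_0)}$. We apply the Cauchy--Schwarz inequality to
both identities and multiply:
\[
  |w^-(\xi)|\,w^+(\xi')\,e^{-\tilde\Lambda(t')}
  \le(1+o(1))\Bigl(\int_t^{t_0}|\Delta|^2\int_{t_0}^{t'}|\Delta|^2\Bigr)^{1/2}
  \le(1+o(1))\,R .
\]
The variation of $X$ is exponentially small, so the logarithm of the left hand
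side is $\sigma^-(\xi)+\sigma^+(\xi')+o(1)$.

If $M=0$, take the path with $X$ constant and
$w=c_+e^\Lambda-c_-e^{-\Lambda}$, where $c_\pm=(1+o(1))e^{\sigma^\pm}$ are fitted
to the ends. By (\ref{eq:Xw}) it has
$|\Delta|^2=(2a+\Ord(x))\min(c_+e^\Lambda,c_-e^{-\Lambda})^2$, and hence
$\frac12\int|\Delta|^2=(1+o(1))c_+c_-$.
\end{proof}

\subsection{Three conditions for crossing}

For a chain $\bxi=(\xi_1,\dots,\xi_\ell)$ with $t_1<\dots<t_\ell$, let
\[
  \A_\ell(\bxi)=S^+(\xi_1)+\sum_{j<\ell}A(\xi_j,\xi_{j+1})-S^-(\xi_\ell)
  =\sum_j\Lc(\xi_j)+\sum_{j<\ell}R(\xi_j,\xi_{j+1}).
\]
At a local minimum, or at a local maximum where all the terms are differentiable,
the first variation in $\xi_j$ shows that $J$ and the energy take the same values
on the two arcs that meet at $\xi_j$. So does $y$, which is nonnegative on both.
The arcs then form a homoclinic orbit with $\ell$ turns, or \emph{bumps}.

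We call $\Omega$ \emph{passable} if at least one of the following conditions
holds.
\begin{itemize}
\item[(P1)] For some $\ell\le3$ and some compact set $\Nc$ of chains,
$\min_\Nc\A_\ell<\min_{\partial\Nc}\A_\ell$.
\item[(P2)] For some compact set $\Nc\subset\R^2$,
$\max_\Nc\Lc>\max_{\partial\Nc}\Lc$.
\item[(P3)] For some $e\in\Gamma\setminus\{0\}$ with $\alpha_e=0$, and some closed
set $\Nc\subset\R^2$ that is $e$-invariant and compact modulo $e$,
$\min_\Nc\Lc<\min_{\partial\Nc}\Lc$.
\end{itemize}
The last one can hold only if $\Omega$ is rational.

\begin{proposition}\label{prop:cross}
If every $\Omega\in\K$ is passable, then (a) and (b) of Theorem~\ref{thm:main}
hold.
\end{proposition}

\begin{proof}
Fix $\Omega\in\K$. In our coordinates the torus $\Tc_{\Omega+\lambda\gamma}$ is
$J=\gamma$, and its whiskers have generating functions
$S^\pm_\gamma=\gamma\chi-\gamma^2t/2+(\text{periodic})$. Let
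$\A_\ell^{\gamma,\gamma'}$ be defined as $\A_\ell$, with $S^+_\gamma$ and
$S^-_{\gamma'}$ at the two ends. The inequalities (P1) and (P2) persist for
$\A_\ell^{\gamma,\gamma'}$ if $\gamma,\gamma'$ are small, and an interior
extremum is a heteroclinic orbit. This proves (a). The inequality (P3) persists
for $\A_1^{\gamma,-\gamma}$, which is $e$-periodic.

Let $\Uc$ be an open invariant set. We say that $\Uc$ \emph{reaches} a torus if it
contains a point of the graph of its stable whisker over $x=-\pi$. The reached
tori form an open set. We claim that, for all small $\gamma\ne0$, if $\Uc$ reaches
the torus $J=\gamma$ then it reaches the torus $J=-\gamma$.

Let the given point of $\Uc$ lie over $\xi_0$, and let $R_\gamma$ be the
function~(\ref{eq:R}) of the torus $J=\gamma$. Choose $m\in\Gamma$ with
$T_m\to\infty$ and $\alpha_m-\gamma T_m$ bounded, and consider on $\Nc+m$ the
function
\begin{equation}\label{eq:step}
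  R_\gamma(\xi_0,\xi_1)+\A_\ell^{\gamma,-\gamma}(\bxi).
\end{equation}
Translation by $m$ changes the second term by a constant. In cases (P1) and (P2)
the first term tends to zero uniformly, by Lemma~\ref{lm:pass}(a). So
(\ref{eq:step}) has an interior minimum or maximum, and in the latter case it is
differentiable by Lemma~\ref{lm:pass}(b). In case (P3) we minimize over the part
of $\Nc+m$ where $|t_1-T_m|\le T_m/2$. The term $R_\gamma\ge0$ tends to zero at
the translate of a fixed minimum point of $\A_1^{\gamma,-\gamma}$, and it is at
least $c\gamma^2T_m$ at the two ends. So the minimum is again interior.

In all cases we get an orbit that starts over $\xi_0$ and ends on the stable
whisker of $J=-\gamma$, with $R_\gamma(\xi_0,\xi_1)\to0$. By
Lemma~\ref{lm:pass}(b) its initial point tends to the given point of $\Uc$. This
proves the claim.

Suppose now that $\Uc$ reaches some torus with ratio in $\K$. Take the largest
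interval around this ratio in which the reached ratios are dense. By the claim,
it has no endpoint in $\K$. So they are dense in $\K$. To obtain (b), let $\Uc_j$
be the union of the orbits that visit the first $j+1$ neighborhoods (taken open)
in order. Clearly $\Uc_0$ reaches $\Tc_{\Omega_0}$. If $\Uc_j$ reaches a torus
with ratio in $\K$, it reaches one that lies in the next neighborhood, and then so
does $\Uc_{j+1}$.
\end{proof}

\section{Rigidity of a torus that is not passable}\label{sect:rigid}

\subsection{Valleys of minimal homoclinic orbits}\label{sect:valleys}

In this subsection we assume that $\Omega$ is not passable and that $\Lc$ is not
constant. We subtract a constant so that $\min\Lc=0$. The zero set of $\Lc$ is an
analytic set of dimension at most one, hence a finite graph modulo $\Gamma$ (see
\cite{BM88} for the finiteness properties of analytic sets used here). Let $Z$ be
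one of its components in $\R^2$, and consider its stabilizer in $\Gamma$.
\begin{itemize}
\item If the stabilizer is trivial, $Z$ is compact and (P1) holds.
\item If it has rank two, the components of $\R^2\setminus Z$ are bounded, and
(P2) holds on the closure of any of them.
\item If it is generated by a vector $e$ with $\alpha_e=0$, then (P3) holds.
\end{itemize}
So the stabilizer is generated by a vector $e$ with $\alpha_e\ne0$. We fix a
closed $e$-invariant neighborhood $\V$ of $Z$, compact modulo $e$, that contains
no other zero of $\Lc$.

The functions $\chi^\pm$ are proper on $\V$. They are finite-to-one on $Z$, since
otherwise a whole level line of $\chi^\pm$ would lie in $Z$, by analyticity. So
there is a set $\Dc\subset\R$, finite modulo $\alpha_e$, with the following
property. Over each interval of $\R\setminus\Dc$, and in either system
$(\chi^\pm,\sigma^\pm)$, the set $Z$ consists of finitely many disjoint analytic
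graphs, along each of which $\Lc$ vanishes to a constant finite order.

Let $\Nc$ be a closed set of chains of length $\ell\le3$, invariant under the
diagonal translation by $e$ and compact modulo $e$. If the set $Y$ of minimum
points of $\A_\ell$ on $\Nc$ lies in the interior of $\Nc$, we call $Y$ a
\emph{valley}. For instance, $Z$ and its translates by $\Gamma$ are valleys. A
compact component of $Y$ would have a compact neighborhood in $\Nc$ whose boundary
misses $Y$, which is (P1). Hence the components of $Y$ are unbounded. After a
translation by a multiple of $e$, we see that
\begin{equation}\label{eq:cont}
  \parbox{0.85\textwidth}{for any compact interval and either sign, $Y$ contains a
  continuum on which $\chi^\pm(\xi_1)$ ranges exactly over that interval.}
\end{equation}
We may therefore define
\[
  h(\chi)=\min\{\sigma^-(\xi):\xi\in Z,\ \chi^-(\xi)=\chi\},\qquad
  g_Y(\chi)=\min\{\sigma^+(\xi_1):\bxi\in Y,\ \chi^+(\xi_1)=\chi\}.
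\]
The function $h$ is analytic off $\Dc$ and has one-sided limits at $\Dc$.

We fix a sequence $\M\subset\Gamma$ with $\alpha_m\to0$ and $T_m\to\infty$. For
irrational $\Omega$ we let $m_2/m_1$ run over the convergents of $\Omega$. For
rational $\Omega$ we take the multiples of a vector with $\alpha_m=0$. Given a
valley $Y\subset\Nc$ with $\ell\le2$, let $Y*m$ be the set of minimum points of
$\A_{\ell+1}$ on
\[
  \bigl\{(\xi_0,\bxi)\in\V\times(\Nc+m):\ |\chi^+(\xi_1)-\chi^-(\xi_0)|\le1\bigr\}.
\]
This set is compact modulo $e$, and $t_1-t_0=T_m+\Ord(1)$ on it.

\begin{lemma}\label{lm:valley}
Let $Y$ be a valley with $\ell\le2$, and let $m\to\infty$ in $\M$.
\begin{itemize}
\item[\rm(a)] For large $m$, the set $Y*m$ is a valley, and
$R(\xi_0,\xi_1)\le Ce^{-T_m/2}$ on it.
\item[\rm(b)] Let $(\xi_0,\bxi)$ be a limit of points $(\xi_0^m,\bxi^m-m)$ with
$(\xi_0^m,\bxi^m)\in Y*m$. Then $(\xi_0,\bxi)\in Z\times Y$ and
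$\chi^-(\xi_0)=\chi^+(\xi_1)$. If this value $\chi$ is not in $\Dc$, then
$\sigma^-(\xi_0)=h(\chi)$ and $\sigma^+(\xi_1)=g_Y(\chi)$.
\item[\rm(c)] There is a constant $\kappa_Y$ such that $g_Y=\kappa_Y-h$ off $\Dc$.
\item[\rm(d)] The restriction of $h$ to $\R\setminus\Dc$ extends continuously to
$\R$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta_m$ be the minimum of $\A_{\ell+1}-\min_\Nc\A_\ell$. This function is
the sum of the three nonnegative terms $\Lc(\xi_0)$,
$\A_\ell(\bxi)-\min_\Nc\A_\ell$ and $R(\xi_0,\xi_1)$. Taking $\xi_0\in Z$ and
$\bxi\in Y+m$ with $\chi^-(\xi_0)=\chi^+(\xi_1)$, we get
$\delta_m\le Ce^{-T_m/2}$ from Lemma~\ref{lm:pass}(a). On the boundary one of the
three terms is at least $c/T_m$. This proves (a) and the first assertion of (b).

By Lemma~\ref{lm:pass}(c) and (\ref{eq:transl}), for $\xi_0$ bounded and
$\chi=\chi^-(\xi_0)$ we have
\begin{equation}\label{eq:two}
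  \sigma^-(\xi_0)+\sigma^+(\xi_1-m)-\Lambda_m(\chi)\
  \begin{cases}
    \le\ln\delta_m+o(1)&\text{on }Y*m,\\
    \ge\ln\delta_m-o(1)&\text{on }Z\times(Y+m),\text{ if }\chi^+(\xi_1)=\chi .
  \end{cases}
\end{equation}

Next we show that $\Lambda_m-\Lambda_m(0)\to0$ uniformly. If $\Omega$ is rational,
$\Lambda_m$ is a growing multiple of a fixed function. By (\ref{eq:cont}) and
(\ref{eq:two}), $\Lambda_m(\chi)=-\ln\delta_m+\Ord(1)$ for every $\chi$, so that
function is constant. If $\Omega$ is irrational, this is a known refinement of
the Denjoy--Koksma inequality \cite{Her79}. Indeed, in the Fourier series of
$\Lambda_m$ the harmonic $k$ of $a$, with $k_2\ne0$, is multiplied by
$\lambda(e^{-ik_2\alpha_m}-1)/(i\scprod k\omega)$. This factor tends to zero. It
is bounded by $2\pi\lambda|k_2|$: for $|k_2|<m_1$ because
$2\pi|\scprod k\omega|\ge|\alpha_m|$, and for $|k_2|\ge m_1$ because it is at most
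$T_m$. Dominated convergence applies.

Let $\kappa_Y$ be the infimum of $h+g_Y$ on $\R\setminus\Dc$. Given
$\chi\notin\Dc$, use the second line of (\ref{eq:two}) with the translate of a
chain realizing $g_Y(\chi)$ and with the point realizing $h(\chi+\alpha_m)$. This
gives $\limsup(\ln\delta_m+\Lambda_m(0))\le\kappa_Y$. By the first line, every
limit point as in (b) then satisfies
$\sigma^-(\xi_0)+\sigma^+(\xi_1)\le\kappa_Y$. By (\ref{eq:cont}) there are limit
points over every $\chi$. This proves (b) and (c).

For (d), let $\chi_0\in\Dc$. Apply (\ref{eq:cont}) to $Y*m$ and a small interval
around $\chi_0$, and take a Hausdorff limit of the projections of the continua to
$\xi_0$. The limit is a continuum that lies over the whole interval. By (b), it
is contained in the union of the graph of $h$ and a finite set. So the one-sided
limits of $h$ at $\chi_0$ agree.
\end{proof}

From now on $h$ denotes the continuous extension. By (c), the first points of
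every valley with $\ell\le2$ contain a curve $\sigma^+=\kappa_Y-h(\chi^+)$. In
this sense the valleys are parallel.

\subsection{The hyperbolic action}

We now construct a normal form that removes only terms which are not resonant
with respect to the hyperbolic exponents. It involves no small divisors. We give
$J$ weight~2 and $x,y,u,v$ weight~1, and we put $\zeta=\max(|J|^{1/2},|x|,|y|)$.
We denote by $P=y^2/2+\cos x-1$ the energy of the pendulum.

\begin{lemma}\label{lm:nf}
Let $|\mu|\le\mu_0$ and $N\ge2$.
\begin{itemize}
\item[\rm(a)] Near the torus there are $\Gamma$-periodic canonical coordinates,
again denoted $(\chi,J,u,v)$, in which the Hamiltonian is
$K_N(\chi,t,J,uv)+\Ord(\zeta^{2N+2})$. Here
\[
  K_N(\chi,t,J,E)=\tfrac12J^2+E\,\bigl(a+\Ord(|J|+|E|)\bigr)
\]
is a polynomial in $(J,E)$. The new $\chi,J$ differ from the old ones by
$\Ord(\zeta^2)$, and the new $u,v$ differ from (\ref{eq:uv}) by $\Ord(\zeta^3)$.
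Passing from $N$ to $N+1$ changes the coordinates by $\Ord(\zeta^{2N})$, and adds
to $K_N$ terms of degree $N+1$.
\item[\rm(b)] Let $E_N=uv$ in the new coordinates. There is a uniform $c>0$ such
that, if $N|\mu|\le c$, then $E_N$ is holomorphic for $|\im\chi|<\rho/2$ and
$\zeta<2r_N$, where $r_N=c/N$. For $\zeta\le r_N$ we have, uniformly,
\[
  |\dot E_N|\le(\zeta/2r_N)^{2N},\qquad
  E_N=P+\Ord\bigl(|P|^2+|\mu|+4^{-N}\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We complete (\ref{eq:uv}) to a canonical change by adding to $J$ a quadratic form
in $(x,y)$ of size $\Ord(\mu)$. The Hamiltonian becomes $a\,uv+G$, where $G$ is
uniformly bounded and has only terms of even weight $\ge4$. For $n=2,\dots,N$ we
remove the part $g$ of $G$ formed by the monomials $J^lu^iv^j$ of weight $2n$ with
$i\ne j$. The generator $W$ is obtained by integrating each monomial along the
flow of $a\,uv$, over the half-line on which it decays. In time $s$ this flow
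fixes $\chi$, multiplies $u^iv^j$ by a factor of modulus at most $e^{-3|s|/2}$,
and adds $\Ord(\mu s)uv$ to $J$. So the integrals converge. As $W$ vanishes to
second order at $u=v=0$, we get (a).

For (b) we use the norm $\|G\|=\sum\sup|G_{lij}|\,\varrho^{2l+i+j}$, where the
supremum is over real $t$, a strip in $\chi$, and complex $|\mu|\le c_1/N$. Each
step reduces $\varrho$ and the strip by a fraction $1/(10N)$ of their initial
size. Initially $\|G\|\le C\varrho^4$. If $c_1$ is small, then
\[
  \|W\|\le\|g\|\int_0^\infty e^{-3s/2}(1+C|\mu|s)^n\,ds\le\|g\| .
\]
The time derivative of $W$ cancels in the homological equation, and the new
perturbation is
\[
  G'=G-g+\sum_{j\ge1}\frac1{j!}\operatorname{ad}_W^j\Bigl(G-\frac g{j+1}\Bigr).
\]
By Cauchy estimates, if $\varrho=c_2/N$ with $c_2$ small,
\[
  \|G'\|\le\|G\|-\|g\|+CN^2\varrho^{-2}\|g\|\,\|G\|\le\|G\|-\tfrac12\|g\| .
\]
So $\|G\|\le C\varrho^4$ at every step, and the norms of the generators add up to
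at most $C\varrho^4$. The composed change is thus close to the identity on the
scale of the polydisc. Hence $E_N$ is holomorphic for $\zeta<2r_N$, with
$|E_N|\le C/N^2$ and $|\dot E_N|\le1$. Since $\dot E_N$ has weight greater than
$2N$, the Schwarz lemma gives the first estimate. For $\mu=0$ the construction
involves only the pendulum, and gives $P=E_N+\Ord(E_N^2)+\Ord(4^{-N})$. A Cauchy
estimate in $\mu$ gives the second one.
\end{proof}

We identify an orbit $z$ with its value at $t=0$. The orbits then form a
symplectic 4-manifold, on which $\Gamma$ acts. Those that pass through the graphs
of Lemma~\ref{lm:whisk} with $x\ne0$ form two Lagrangian surfaces $\W^\pm$. The
flow of $K_N$ acts on $(\chi,J,E,\ln u)$, and also on $(\chi,J,E,\ln v)$. We
denote by $\Phi_m$ this flow from time $0$ to time $T_m$, followed by
$\chi\mapsto\chi-\alpha_m$. Here $N$ is always taken as large as the required
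order of approximation demands. We have $\Phi_{m+m'}=\Phi_{m'}\circ\Phi_m$.
Along the flow
\begin{equation}\label{eq:flowK}
  \dot\chi=J+\Ord(E),\qquad\dot J=\Ord(E),\qquad\dot E=0 .
\end{equation}
So, for $|J|,|E|\le T^{-3}$, each derivative of the flow over a time $T$ is
bounded by a power of $T$.

\begin{lemma}\label{lm:psi}
There are $C^\infty$ maps $\Psi^\pm=(\chi,J,E,\sigma)$, defined near $\W^\pm$,
with the following properties.
\begin{itemize}
\item[\rm(a)] On $\W^\pm$ we have $\Psi^\pm=(\chi^\pm,0,0,\sigma^\pm)$. The
pull-back of $d\chi\wedge dJ\pm d\sigma\wedge dE$ agrees with the symplectic form
to infinite order along $\W^\pm$. At points of $\W^-$, the derivatives of order
$n\le N/20$ of the component $E$ are the limits, as $t\to\infty$, of those of
$z\mapsto E_N(z(t))$.
\item[\rm(b)] Let $z$ be a minimizer for $A(\xi,\xi'+m)$, with $\xi,\xi'$ bounded,
$T_m\to\infty$ and $R\le Ce^{-T_m/2}$. For every $n$, up to errors
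$\Ord(e^{-nT_m})$, the points $\Psi^-(z)$ and $\Phi_m^{-1}\Psi^+(z-m)$ have the
same components $\chi,J,E$, and their components $\sigma$ add up to $\ln E$.
Moreover $e^{-2T_m}\le E\le e^{-T_m/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N\ge20$. Define $\Psi^-_t(z)$ by taking the normal coordinates
$(\chi,J,uv,\ln v)$ of $z(t)$ and flowing them back to time $0$ with $K_N$. This
map is symplectic. Let $z_*$ range over a compact part of $\W^-$. The vector
field has Lipschitz constant at most~2 near the real domain. So, for large $t$
and complex $|z-z_*|\le e^{-6t}$, we have $\zeta(z(t))\le e^{-t/2}$ and
$|v|\ge e^{-2t}$. Only the remainder of the normal form contributes to
$\partial_t\Psi^-_t$, and hence $|\partial_t\Psi_t^-|\le e^{-Nt/2}$ on this ball.

By Cauchy estimates, the derivatives of $\Psi^-_t$ of order $n\le N/20$ are
bounded on the half ball, and at $z_*$ they converge with error
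$\Ord(e^{-Nt/5})$. The same estimate shows that the limits do not change when $N$
is increased. By Borel's lemma they are the derivatives along $\W^-$ of a
$C^\infty$ map $\Psi^-$. We define $\Psi^+$ in the same way, with $\ln u$ and
$t\to-\infty$. This gives (a).

For (b), write $T=T_m$. By Lemma~\ref{lm:pass}(b), the orbits $z$ and $z-m$ are
$Ce^{-T/4}$-close to $\W^-$ and $\W^+$. Taylor's formula gives
\[
  \Psi^-(z)=\Psi^-_{T/50}(z)+\Ord(e^{-cNT}),\qquad
  \Psi^+(z-m)=\Psi^+_{-T/50}(z-m)+\Ord(e^{-cNT}),
\]
with $c$ independent of $N$. Between the times $T/50$ and $49T/50$ we have
$\zeta\le Ce^{-T/100}$, so $z$ solves the equations of $K_N$ with an error
$\Ord(e^{-cNT})$. Integrating the equation for $v$ forward and that for $u$
backward, we find $u,v\ge e^{-2T}$ on this interval. So $\ln u$ and $\ln v$ also
follow the flow of $K_N$, with error $\Ord(e^{(3-cN)T})$. Thus the two points in
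(b) come, up to such an error, from the same point $z(T/2)$, at which
$\ln u+\ln v=\ln E$. Finally $\ln E=-\Lambda_m(\chi)+\Ord(1)$, and
$a=1+\Ord(\mu)$.
\end{proof}

\subsection{The symmetry of the splitting}

Let $z^+(\chi,\sigma)$ be the orbit of $\W^+$ with
$(\chi^+,\sigma^+)=(\chi,\sigma)$, shifted by $-2\pi$ in $x$. Near a critical point
of $\Lc$ it is close to $\W^-$. We denote by $\widehat E(\chi,\sigma)$ the
component $E$ of $\Psi^-(z^+(\chi,\sigma))$. This is the hyperbolic action with
which the unstable whisker comes back to the torus.

\begin{proposition}\label{prop:rigid}
Let $|\mu|\le\mu_0$, and suppose that $\Omega$ is not passable. Then there is a
continuous function $g:\R\to\R$, analytic outside a closed discrete set, such
that:
\begin{itemize}
\item[\rm(a)] the curve $\sigma^+=g(\chi^+)$ consists of minimum points of $\Lc$,
and contains a point with $|t|\le\pi\lambda$;
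\item[\rm(b)] the function $\partial_\chi\widehat E+g'(\chi)\,\partial_\sigma\widehat E$
vanishes to infinite order at all points of this curve outside a closed discrete
set.
\end{itemize}
\end{proposition}

\begin{proof}
If $\Lc$ is constant, the whiskers coincide, $\widehat E=0$, and a constant $g$
will do. So we may use Section~\ref{sect:valleys}. The Taylor series of
$\widehat E$ is $\Gamma$-invariant. By (\ref{eq:transl}), the other properties
of the curve are then preserved by $\Gamma$, and the condition on $t$ can be met
by a final translation.

\smallskip\noindent\emph{Step 1: the curve.}
The first points of the valley $Z*m$ contain the curve
$\sigma^+=\kappa_{Z*m}-h(\chi^+)$. These curves lie in $\V$, so the constants
converge along a subsequence to some $\kappa$. Put
\[
  g=\kappa-h,\qquad\tau=\sigma^+-g(\chi^+),\qquad\tau_m=\kappa_{Z*m}-\kappa .
\]
By Lemma~\ref{lm:valley}(b) the curve $\tau=0$ lies in $Z$. Fix a point $\xi_*$ of
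it with $\chi^\pm(\xi_*)\notin\Dc$; this leaves out a closed discrete set. Near
$\xi_*$ the curve is the graph $\sigma^-=h(\chi^-)$. Let $\I$ be a small open
interval around $\chi^-(\xi_*)$, with closure disjoint from $\Dc$. Over $\I$ we
have two analytic arcs of $Z$,
\[
  Z^-:\ \sigma^-=h(\chi^-),\qquad\qquad Z^+:\ \sigma^+=g_Z(\chi^+).
\]

\smallskip\noindent\emph{Step 2: two Lagrangian surfaces.}
Let $\Sigma^-$ be the image under $\Psi^-$ of the orbits $z^+$ near the arc $Z^-$.
Let $\Sigma^+$ be the image under $\Psi^+$ of the orbits of $\W^-$, shifted by
$2\pi$, near the arc $Z^+$. Both are Lagrangian to infinite order along their
arcs. Suppose that $\Lc$ vanishes to order $\nu+1$ on $Z^-$; then $\nu$ is odd.
The distance between the whiskers is comparable to $|\nabla\Lc|$, so on
$\Sigma^-$
\[
  (J,E)=\tau^\nu(J_1,E_1)+\Ord(\tau^{\nu+1}),\qquad(J_1,E_1)\ne0 .
\]
At order $\tau^{\nu-1}$ the Lagrangian condition reads $J_1=h'E_1$. So
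$E_1\ne0$, and $(\chi,E^{1/\nu})$ are smooth coordinates on $\Sigma^-$. The same
holds for $\Sigma^+$, with an odd number $\nu'$. Let $p=\nu\nu'$ and
$\eta=E^{1/p}$. We write $\Sigma^-$ and $\Phi_m^{-1}\Sigma^+$, for $m\in\Gamma$,
as graphs
\[
  (J,\sigma)=(J^-,s^-)(\chi,\eta),\quad\chi\in\I;\qquad\qquad
  (J,\sigma)=(J^+_m,s^+_m)(\chi,\eta),\quad\chi\in\I+\alpha_m .
\]
The functions $J^-$ and $J_m^+$ vanish at $\eta=0$. As $T_m\to\infty$, the
derivatives of $J^+_m$ and $s^+_m$ for $|\eta|\le T_m^{-4}$ are bounded by powers
of $T_m$. The Lagrangian conditions give, to infinite order in $\eta$,
\begin{equation}\label{eq:lagr}
  p\,\eta^{p-1}\,\partial_\chi(s^-+s^+_m)=\partial_\eta(J^--J^+_m).
\end{equation}

\smallskip\noindent\emph{Step 3: for all $m\in\Gamma$, the difference $J^+_m-J^-$
vanishes to infinite order in $\eta$ over $\I\cap(\I+\alpha_m)$.}
Suppose that $J_m^+-J^-=d_m(\chi)\eta^n+\Ord(\eta^{n+1})$ for all $m$. This is true
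for $n=1$, and we have to show that all the $d_m$ vanish.

Fix $m'\in\Gamma$ and $\chi\in\I\cap(\I+\alpha_{m'})$, and let $m\to\infty$ in
$\M$. By (\ref{eq:cont}), the valley $(Z+m')*m$ contains a chain $(\xi_0,\xi_1)$
with $\chi^-(\xi_0)=\chi$. It is a homoclinic orbit with two bumps. By
Lemma~\ref{lm:valley}(b), $\xi_0$ tends to $Z^-$ and $\xi_1-m-m'$ tends to $Z^+$.
By Lemma~\ref{lm:psi}(b), the functions $J^-$ and $J^+_{m+m'}$ agree up to
$\Ord(\eta^{n+1})$ at a point $(\chi+\Ord(\eta),\eta)$, where $\eta>0$ is
exponentially small in $T_m$. The derivatives grow only polynomially, so
\begin{equation}\label{eq:dto0}
  d_{m+m'}(\chi)\to0 .
\end{equation}

On the other hand, the graphs $J^+_{m+m'}$ and $J^+_m$ are the images under
$\Phi_m^{-1}$ of the graphs $J^+_{m'}$ and $J^+_0$. By (\ref{eq:flowK}), this map
only translates the leading term of the difference of two graphs that vanish at
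$\eta=0$. So
\[
  d_{m+m'}(\chi)-d_m(\chi)=(d_{m'}-d_0)(\chi-\alpha_m).
\]
The left hand side tends to zero by (\ref{eq:dto0}), and $\alpha_m\to0$. Hence
$d_{m'}=d_0$ on $\I\cap(\I+\alpha_{m'})$, for every $m'\in\Gamma$. Letting
$m'\to\infty$ in $\M$ and using (\ref{eq:dto0}) once more, we get $d_0=0$.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $m\to\infty$ along the subsequence of Step~1. Every point of the curve
$\tau=\tau_m$ near $\xi_*$ is the first point of a chain in $Z*m$. By
Lemmas~\ref{lm:valley}(b) and~\ref{lm:psi}(b), its coordinates $(\chi,\eta)$ on
$\Sigma^-$ satisfy, for every $n$,
\[
  p\ln\eta=(s^-+s^+_m)(\chi,\eta)+\Ord(e^{-nT_m}).
\]
By Step~3 and (\ref{eq:lagr}), the $\chi$-derivative of $s^-+s^+_m$ is
$\Ord(e^{-nT_m})$ for these values of $\eta$. Its $\eta$-derivative is bounded by
a power of $T_m$, which is negligible compared with $p/\eta$. So $\eta$, and with
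it $\widehat E$, is constant along the curve $\tau=\tau_m$ up to
$\Ord(e^{-nT_m})$. Since $|\tau_m|^\nu$ is comparable to $E\ge e^{-2T_m}$, we have
$\tau_m\ne0$, and the error is smaller than any power of $|\tau_m|$. By induction
on the order, the Taylor coefficients of $\widehat E$ in $\tau$ do not depend on
$\chi^+$. This is (b).
\end{proof}

\section{Continuation of the symmetry to the singularity}\label{sect:complex}

In this section $0<|\mu|\le\eps^r$ with $r>2$, and $o(1)$ denotes a quantity that
tends to zero with $\eps$, uniformly in $\mu$ and $\Omega$.

\subsection{The hyperbolic action in complex time}

We use $s=\sigma-\ln(4\sqrt2)$ instead of $\sigma$, so that for $\mu=0$ the orbit
$z^+(\chi,s)$ has $x=x_0(t+s)-2\pi$. By Lemma~\ref{lm:whisk}, this orbit is
defined for complex $(\chi,s)$ and real $t$, as long as $t+\re s$ is negative
enough. We set
\[
  N=\lfloor|\mu|^{-1/4}\rfloor,\qquad e^{-T}=r_N/C_1,\qquad
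  \Ec(\chi,s)=E_N\bigl(z^+(\chi,s)(T)\bigr),
\]
where $C_1$ is a large uniform constant.

\begin{lemma}\label{lm:complex}
For small $\eps$, the function $\Ec$ is holomorphic on the domain
$|\im\chi|\le\rho/4$, $|\re s|\le3$, $d:=\pi/2-|\im s|\ge\lambda$. On this domain
$\zeta(z^+(T))\le Ce^{-T}$, and
\begin{equation}\label{eq:Emeln}
  \frac{\Ec(\chi,s)}\mu=-i\sum_k\frac{2\pi\beta_k^2}{\sinh(\pi\beta_k/2)}\,
  f_k\,e^{i(k_2\chi-\beta_ks)}+\Ord(1)+o(1)\,d^{-2}=\Ord(d^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
Assume $\im s\ge0$. Write $x=x_0(t+s)-2\pi+x_1$ and $\nu=|\mu|d^{-2}$. At a fixed
time $-t_*$, with $t_*$ large, the deviation from the unperturbed orbit is
$\Ord(\mu)$. Let $\delta(t)=|t+s-i\pi/2|\ge d$. For $|t|\le t_*$, and as long as
$|x_1|\le1$ and $|\im\chi(t)|<\rho/2$,
\[
  \ddot x_1-x_1\cos x_0=\Ord\bigl(\delta^{-2}(|\mu|+|x_1|^2)\bigr),\qquad
  \dot J=\Ord(\mu\delta^{-2}).
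\]
The homogeneous equation has the solutions $\sech(t+s)=\Ord(\delta^{-1})$ and
$\sech(t+s)\int_{i\pi/2}^{t+s}\cosh^2=\Ord(\delta^2)$, with Wronskian~1. Since
$\int\delta^{-3}dt\le Cd^{-2}$, variation of constants gives
\[
  |x_1|+\delta|\dot x_1|\le Cd^{-2}\bigl(|\mu|+\sup|x_1|^2\bigr).
\]
We have $\nu d^{-2}\le|\mu|/\eps^2=o(1)$. So the left hand side stays below
$C\nu$, while $J$ and $\chi(t)-\chi$ are $\Ord(\mu/d)$.

For $t\ge t_*$, and as long as $|x_1|\le e^{-t}$, we have
$\ddot x_1-x_1=\Ord(|\mu|e^{-t}+e^{-2t}|x_1|)$. Hence
$|x_1|+|\dot x_1|\le C\nu e^t$. This remains valid up to time $T$, because
$\nu e^{2T}=\Ord(|\mu|^{1/2}/\eps)=o(1)$. Also $J=\Ord(\mu/d)=o(e^{-2T})$ and
$\chi(t)-\chi=o(1)$. So $\zeta\le Ce^{-T}\le r_N$ at time $T$, and
Lemma~\ref{lm:nf}(b) applies.

Finally $\dot P=\mu F\,y\sin x$ and $P(-\infty)=0$. The times $|t|\ge t_*$
contribute $\Ord(\mu)$ to $P(T)$. For $|t|\le t_*$, the function $Fy\sin x$ is
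$\Ord(\delta^{-3})$ and differs from its unperturbed value by $o(1)\delta^{-3}$.
So $P(T)=\Ord(\nu)$ and
\[
  \frac{\Ec}\mu=\int_{-\infty}^\infty F(\chi,t)\,\frac d{dt}\bigl(2\sech^2(t+s)\bigr)\,dt
  +\Ord(1)+o(1)d^{-2}.
\]
Integrating by parts and term by term gives (\ref{eq:Emeln}).
\end{proof}

\begin{lemma}\label{lm:cont}
Let $\eps$ be small and let $\Omega$ not be passable. Let $(\chi_*,s_*)$, with
$|s_*|\le1$, be a point at which Proposition~\ref{prop:rigid}(b) holds. Then, for
real $\chi$ and for $s,s'$ with $|\re s|,|\re s'|\le1$ and
$|\im s|,|\im s'|\le\pi/2-2\lambda$,
\begin{align}
  \bigl|\Ec_\chi(\chi,s)\,\Ec_s(\chi,s')-\Ec_s(\chi,s)\,\Ec_\chi(\chi,s')\bigr|
  &\le\mu^4,\label{eq:W}\\
  \bigl|\Ec_\chi(\chi_*,s)+g'(\chi_*)\,\Ec_s(\chi_*,s)\bigr|
  &\le\bigl(1+|g'(\chi_*)|\bigr)\mu^4 .\label{eq:Lin}
\end{align}
\end{lemma}

\begin{proof}
Let $n=\lfloor N/\ln^2N\rfloor$. The orbit $z^+(\chi_*,s_*)$ lies on $\W^-$. So,
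for $t\ge T$ and $(\chi,s)$ within $e^{-6t}$ of $(\chi_*,s_*)$, Gronwall's
inequality gives $\zeta(z^+(t))\le r_Ne^{-(t-T)/2}$. By Lemma~\ref{lm:nf}(b),
$|\dot E_N|\le4^{-N}e^{-N(t-T)}$ there. By Lemma~\ref{lm:psi}(a) and Cauchy
estimates, the Taylor coefficients of $\Ec$ and $\widehat E$ at $(\chi_*,s_*)$, up
to order $n$, differ by at most
\[
  \int_T^\infty4^{-N}e^{-N(t-T)}e^{6nt}\,dt\le4^{-N}e^{6nT}\le2^{-N}.
\]

Let $V(\chi,s,s')$ be the function in (\ref{eq:W}). With $\widehat E$ in place of
$\Ec$ it vanishes to infinite order at $(\chi_*,s_*,s_*)$, because $g'$ depends
only on $\chi$. The Taylor coefficients of $\Ec$ of order at most $n$ are bounded
by $C^n$. So the Taylor polynomial $V_0$ of $V$, of degree $n-1$, is bounded by
$C^n2^{-N}$ on the product of rectangles
\[
  |\re(\chi-\chi_*)|<4,\quad|\im\chi|<\rho/8,\qquad
  |\re s|,|\re s'|<2,\quad|\im s|,|\im s'|<\pi/2-3\lambda/2 .
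\]
On this domain $|V|\le1$, by Lemma~\ref{lm:complex} and Cauchy estimates. Map each
rectangle conformally onto the unit disc, sending the base point to $0$. By
periodicity we may take $|\chi-\chi_*|\le\pi$. The points of the statement then
go into the polydisc of radius $1-c\lambda$. Since $V-V_0$ vanishes to order $n$
at the center, the Schwarz lemma gives
\[
  |V|\le2(1-c\lambda)^n+C^n2^{-N}.
\]
Now $\lambda\ge|\mu|^{1/2r}$ and $1/2r<1/4$. So $\lambda n$ is at least a positive
power of $1/|\mu|$, and the bound is smaller than $\mu^4$. The same argument in
the single variable $s$, after division by $1+|g'(\chi_*)|$, proves
(\ref{eq:Lin}).
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:cross}, it is enough to show that every $\Omega\in\K$ is
passable when $\eps$ is small. Suppose not. Then there is a sequence of
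parameters $(\eps,\mu,\Omega)$, with $\eps\to0$ and $\Omega\to\Omega_*\in\K$, for
which $\Omega$ is not passable. We omit the index and pass to subsequences when
needed. On the section $x=\pi$ we have $s=-t+\Ord(\mu)$ for bounded $t$. So the
curve of Proposition~\ref{prop:rigid} has points with $s=o(1)$, and
Lemma~\ref{lm:cont} applies.

We look at $\Ec$ near the singularity. Let $d\ge\lambda$ be a scale that tends to
zero, and put $s=i\pi/2-d\vartheta$, with $\vartheta$ in a compact subset of
$\im\vartheta>2$. By (\ref{eq:Emeln}),
\[
  \frac{id^2}{4\pi\mu}\,\Ec(\chi,s)
  =\sum_k\frac{(d\beta_k)^2}{1-e^{-\pi\beta_k}}\,f_k\,
  e^{i(k_2\chi+d\beta_k\vartheta)}+o(1).
\]
The terms are bounded by $C|f_k|e^{\rho|k|/4}$. If
$d\beta_k\to b_k\in[-\infty,\infty]$ for every $k$, dominated convergence gives
\begin{equation}\label{eq:limit}
  \frac{id^2}{4\pi\mu}\,\Ec\Bigl(\chi,\frac{i\pi}2-d\vartheta\Bigr)\longrightarrow
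  \sum_{0<b_k<\infty}b_k^2\,f_k\,e^{i(k_2\chi+b_k\vartheta)} .
\end{equation}
The convergence is locally uniform, and so it extends to the derivatives.

\smallskip\noindent\emph{The scale $d=\lambda$.}
Let $B_b$ be the functions (\ref{eq:Bb}) of the ratio $\Omega_*$. The limit in
(\ref{eq:limit}) is
\[
  Q(\chi,\vartheta)=\sum_{b>0}b^2B_b(\chi)\,e^{ib\vartheta}.
\]
Since $f$ is real and has two independent harmonics, $Q_\vartheta\not\equiv0$. We
use (\ref{eq:W}) with $s=i\pi/2-\lambda\vartheta$ and with $s'$ the complex
conjugate of $i\pi/2-\lambda\vartheta'$. As $\Ec$ is real on real arguments, in
the limit
\[
  Q_\chi(\chi,\vartheta)\,\overline{Q_\vartheta(\chi,\vartheta')}
  =Q_\vartheta(\chi,\vartheta)\,\overline{Q_\chi(\chi,\vartheta')},
  \qquad\chi\in\R .
\]
So, outside a discrete set of $\chi$, we have $Q_\chi=c(\chi)Q_\vartheta$ for all
$\vartheta$. Taking $\vartheta=\vartheta'$ shows that $c(\chi)$ is real. Comparing
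coefficients, $B_b'=ibcB_b$ for all $b>0$, and by conjugation for all $b\ne0$.
Hence each of these $|B_b|$ is constant, and one of them is not zero. It follows
that $c$ is analytic on $\R$, and that
\begin{equation}\label{eq:Qne0}
  Q_\vartheta(\chi,\cdot)\not\equiv0\qquad\text{for every real }\chi .
\end{equation}
If $B_0$ were constant, $\Omega_*$ would be exceptional. This already finishes
the proof if $\Omega_*$ is irrational. So we may assume that $\Omega_*$ is
rational and that $f$ has a nonzero \emph{resonant} harmonic, that is, one with
$k\ne0$ and $k_1+k_2\Omega_*=0$. Put $\gamma=(\Omega-\Omega_*)/\lambda$. Then
$\beta_k=k_2\gamma$ for resonant $k$, and $\lambda\beta_k$ has a nonzero limit for
the other $k\ne0$.

\smallskip\noindent\emph{The case $\gamma\to\pm\infty$.}
We take the second scale $d=1/|\gamma|$, for which $\lambda/d\to0$. Only resonant
harmonics survive in (\ref{eq:limit}), and the limit is
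\[
  \widetilde Q(\chi,\vartheta)=\sum_{k\text{ resonant},\ \pm k_2>0}
  k_2^2\,f_k\,e^{ik_2(\chi\pm\vartheta)},
  \qquad\widetilde Q_\chi\not\equiv0 .
\]
We use (\ref{eq:W}) with $s=i\pi/2-d\vartheta$ and $s'=i\pi/2-\lambda\vartheta'$,
and multiply by $d^2\lambda^3/\mu^2$. The second term is $\Ord(\lambda/d)$. So
$\widetilde Q_\chi(\chi,\vartheta)\,Q_\vartheta(\chi,\vartheta')=0$ identically,
which contradicts (\ref{eq:Qne0}).

\smallskip\noindent\emph{The case $\gamma\to\gamma_*\in\R$.}
Multiplying (\ref{eq:Lin}) by $\lambda^3/\mu$, we get
\[
  \bigl|\lambda Q_\chi(\chi_*,\vartheta)-g'(\chi_*)\,Q_\vartheta(\chi_*,\vartheta)\bigr|
  \le o(1)\bigl(\lambda+|g'(\chi_*)|\bigr)
\]
uniformly in $\chi_*$, where now $o(1)$ tends to zero along the sequence. By
(\ref{eq:Qne0}) and compactness, $g'=\Ord(\lambda)$ at all points of the curve
with $|s|\le1$, outside a discrete set. Since $g$ is continuous, the curve has
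$s=o(1)$ over an interval of $\chi^+$ of length $2\pi$. So, for every real $\chi$,
the function $\Lc$ has a global minimum point that tends to $(\chi,0)$. On the
other hand, by (\ref{eq:meln}),
\[
  \frac{\Lc(\chi,t)-8}\mu\longrightarrow4f_0+\sum_{k\text{ resonant}}
  \frac{2\pi k_2\gamma_*}{\sinh(\pi k_2\gamma_*/2)}\,f_k\,e^{ik_2(\chi+\gamma_*t)}
\]
locally uniformly, where the quotient is read as 4 if $\gamma_*=0$. The limit
must then be constant on the line $t=0$. But the quotients are positive and some
resonant $f_k$ is not zero. This contradiction completes the proof.
\end{proof}

\end{document}
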